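\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\dn}{\partial_\perp}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Random matrix fluctuations in Weyl's law]
{Random matrix fluctuations of the remainder in Weyl's law on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

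\begin{abstract}
We study the remainder $R(\lambda)$ in Weyl's law on a fixed closed surface, for almost every negatively curved metric with respect to a Gaussian measure on a conformal class. For metrics of finite smoothness we prove that $R$ has mean square at least $c\ln\lambda$ and is $\Omega(\ln\lambda)$, the orders predicted by random matrix theory. We also prove that smooth eigenvalue counts in windows of width $\lambda^{-\alpha}$, for small $\alpha>0$, are Gaussian with the GOE variance, and that $R$ smoothed at this scale is bounded by a power of $\ln\lambda$. Slightly weaker results hold for $C^\infty$ metrics. The proofs rest on a trace formula and a diagonal approximation valid for polynomially long times.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Weyl's law}
Consider a closed oriented surface $X$ with a metric $g$ of negative curvature and area $A$. Let $0=\lambda_0<\lambda_1\le\dots$ be the square roots of the eigenvalues of its Laplacian. The remainder in Weyl's law is defined by
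$$
N(\lambda)=\#\{j:\lambda_j\le\lambda\}=\frac{A}{4\pi}\lambda^2+R(\lambda),\qquad\lambda\ge0,
$$
and we put $R(\lambda)=0$ for $\lambda<0$. B\'erard \cite{Be} proved that $R(\lambda)=O(\lambda/\ln\lambda)$. In the other direction, Hejhal \cite{He} and Randol \cite{Ra} showed that $R(\lambda)=\Omega((\ln\lambda)^{1/2-\varepsilon})$ in constant curvature. Jakobson, Polterovich and Toth \cite{JPT} treated variable curvature, with $1/2$ replaced by a dynamical exponent in $(0,1/2]$. They also recorded the conjecture that generically
\begin{equation}\label{folk}
R(\lambda)=O(\lambda^\varepsilon)\qquad\forall\,\varepsilon>0.
\end{equation}

Random matrix theory gives a more precise picture. According to Bohigas, Giannoni and Schmit \cite{BGS} and to Berry \cite{Ber}, the eigenvalues of a generic negatively curved surface fluctuate like those of the Gaussian Orthogonal Ensemble (GOE). Then both the mean square and the maximum of $|R|$ on $[\lambda,2\lambda]$ should be of order $\ln\lambda$. Moreover, for $1\ll L\ll E$ the smooth count $\sum_jf(L(\lambda_j-E))$ should have Gaussian fluctuations with the Dyson--Mehta variance \cite{DM}
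$$
\Sigma^2_{\rm GOE}(f)=2\int_\reals|t|\,|\hat f(t)|^2dt,\qquad
\hat f(t)=\frac1{2\pi}\int_\reals f(x)e^{-itx}dx.
$$
These predictions fail on arithmetic surfaces \cite{He,LS}, so some genericity is needed.

\subsection{Random metrics}
Fix any smooth negatively curved metric $g_0$ on $X$. Let $e_j$ be a real orthonormal basis of its eigenfunctions, with eigenvalues $\mu_j^2$. Fix $s_0\ge60$ and $\beta\ge1$, let $\zeta_j$ be independent standard Gaussian variables, and put
\begin{equation}\label{model}
g=(1+\phi)g_0,\qquad\phi=\sum_j\sigma_j\zeta_je_j,\qquad
\sigma_j=\exp\bigl(-s_0(\ln(\mu_j+e))^\beta\bigr).
\end{equation}
Almost surely $\phi\in C^{50}$. For $\beta=1$ the smoothness of $\phi$ is finite and grows with $s_0$. For $\beta>1$ we have $\phi\in C^\infty$.

The words ``almost every negatively curved metric'' mean almost surely on the event that $g$ is a metric of negative curvature. Every $C^{50}$-neighborhood of a smooth function has positive probability, so such metrics are dense among the negatively curved metrics conformal to $g_0$. The event above is the union over integers $\kappa\ge1$ of the classes
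$$
\cG_\kappa=\{g:\ \|\phi\|_{C^{50}}\le\kappa,\ \ 1+\phi\ge1/\kappa,\ \ K_g\le-1/\kappa\},
$$
where $K_g$ is the curvature. Our results involve the function
$$
\Lambda(\lambda)=\exp\bigl((\ln\lambda)^{1/\beta}\bigr).
$$
Thus $\Lambda(\lambda)=\lambda$ in the case of finite smoothness.

\subsection{Main results}
\begin{theorem}\label{lower}
For almost every negatively curved metric there is $c>0$ such that, for all large $\lambda$ and all $2\le p\le\ln\Lambda(\lambda)$,
$$
\Bigl(\frac1\lambda\int_\lambda^{2\lambda}|R(E)|^p\,dE\Bigr)^{1/p}\ge c\sqrt{p\ln\Lambda(\lambda)}.
$$
In particular, the mean square of $R$ on $[\lambda,2\lambda]$ is at least $c^2\ln\Lambda(\lambda)$, and
$$
\max_{[\lambda,2\lambda]}|R|\ge c\ln\Lambda(\lambda).
$$
\end{theorem}

For $\beta=1$ we get $R(\lambda)=\Omega(\ln\lambda)$, which is the conjectured true order. Taking $\beta>1$ close to $1$ gives $\Omega((\ln\lambda)^{1-\varepsilon})$ for smooth metrics.

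The next theorem confirms the GOE prediction in short windows.

\begin{theorem}\label{goe}
For every $\kappa$ there is $\delta>0$ with the following property. Let $0<\alpha<\delta$, let $f$ be real with $\hat f\in C_0^\infty(\reals)$, and put
$$
Z(E)=\int f\bigl(L(x-E)\bigr)\,dR(x),\qquad L=\Lambda(E)^\alpha.
$$
Let $E$ be uniformly distributed in $[\lambda,2\lambda]$. Then for almost every $g\in\cG_\kappa$ the variable $Z(E)$ converges as $\lambda\to\infty$, in distribution and with all moments, to a centered Gaussian variable of variance $\Sigma^2_{\rm GOE}(f)$.
\end{theorem}

GOE fluctuations of smooth counts were obtained by Rudnick \cite{Ru} and Rudnick--Wigman \cite{RW1,RW2} for random hyperbolic surfaces, and by Naud \cite{Na}, Maoz \cite{Ma} and Moy \cite{Mo1} for random covers. In those results the genus tends to infinity first, and in variable curvature \cite{Mo1} requires $L\le c\ln E$. Closest in spirit to our setting is the recent paper of Moy \cite{Mo2} on smooth spectral statistics of randomly perturbed Schr\"odinger operators near Anosov energy levels. In Theorem \ref{goe} the surface and the metric are fixed, and only the energy is averaged. We know of no earlier result of this kind in windows of polynomially small width.

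Finally, we prove \eqref{folk}, with a logarithmic bound, after smoothing at the same scale. Fix a real even Schwartz function $\rho$ with $\supp\hat\rho\subset[-1,1]$ and $2\pi\hat\rho=1$ on $[-\frac12,\frac12]$. Write $\rho_L(x)=L\rho(Lx)$.

\begin{theorem}\label{upper}
For almost every negatively curved metric there are $\delta,C>0$ such that, for all large $E$ and all $1\le L\le\Lambda(E)^\delta$,
$$
|(\rho_L*R)(E)|\le(\ln E)^C.
$$
\end{theorem}

\begin{remark}
The exponent $\delta$ that we obtain is small. We prove neither the unsmoothed bound \eqref{folk} nor GOE statistics at the scale of the mean spacing. Both would require $L$ close to $E$.
\end{remark}

\subsection{Trace asymptotics for long times}
A window of width $1/T$ involves the closed geodesics of length up to $T$. The trace formula of \cite{JPT} is valid for $T\le c\ln\lambda$, and Faure \cite{Fa} reached any multiple of $\ln\lambda$ for Anosov maps. Beyond such times, the errors attached to exponentially many geodesics cannot be summed in absolute value.

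We keep these errors in exact form instead. Iterating a Hadamard parametrix expresses the trace as a sum over closed \emph{broken} geodesics, and each break costs a power of $\lambda$. We then average over a tiny small-scale component of the metric. Two families of arcs survive this averaging only if they shadow each other. Proposition \ref{count} shows that such pairs have small total weight, apart from the diagonal ones. This controls both the errors in the trace formula (Theorem \ref{trace}) and the moments of its main term (Lemma \ref{moments}).

Small-scale random perturbations have been used to decorrelate phases by Ingremeau and Vogel \cite{IV} and, for sums over periodic orbits, by Gossart \cite{Go}. The diagonal approximation is due to Berry \cite{Ber}, and the role of self-encounters to Sieber and Richter \cite{SR}. Our counting argument is an encoding of the kind used in the moment method for random matrices \cite{FK}.

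\section{Auxiliary lemmas}
We fix $\kappa$ and a reference metric $g_*\in\cG_{2\kappa}$. Unless stated otherwise, all geometric notions in sections 2--4 refer to $g_*$. The constants $C,c>0$ are uniform over $\cG_{2\kappa}$.

\subsection{Geometry at large distances}
Let $M$ be the universal cover of $X$, let $\Gamma$ be the deck group, and let $\cF$ be a bounded fundamental domain. Choose $K_1,K_2>0$ and $r_0\in(0,\frac1{10})$ such that all metrics in $\cG_{2\kappa}$ have curvature $-K_1^2\le K\le-K_2^2$ and injectivity radius at least $10r_0$.

In polar coordinates centered at $y\in M$ the metric is $dr^2+J^2d\theta^2$. The function $J=J(x,y)$ is symmetric. Put $u=\partial_r\ln J$ and $\dn=J^{-1}\partial_\theta$. Then
\begin{equation}\label{polar}
-\Delta_*=\partial_r^2+u\partial_r+\dn^2,\qquad
\partial_ru+u^2+K=0,\qquad
\dn\partial_r=(\partial_r+u)\dn,
\end{equation}
and $K_2\le u\le C$ for $r\ge r_0$. In the next lemma, a derivative means a composition of at most ten of the fields $\partial_r,\dn$.

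\begin{lemma}\label{tame}
The following bounds hold for $r\ge r_0$.

{\rm(i)} The derivatives of $u$, and those of $\ln J$ of positive order, are bounded. The derivatives of the lift of a function $h$ on $X$ are $O(\|h\|_{C^{10}})$.

{\rm(ii)} Suppose that the derivatives of $\partial_rh$ of order at most $m$ are $O(r^k)$, $k\ge0$, and that those of $h$ are bounded on $r=r_0$. Then the derivatives of $h$ of order at most $m$ are $O(r^{k+1})$.

{\rm(iii)} The covariant derivatives of the distance on $M\times M$ of orders $1,2,3$ are bounded.
\end{lemma}

\noindent{\bf Proof.} By \eqref{polar} and induction,
\begin{equation}\label{comm}
\dn^j\partial_rh=(\partial_r+ju)\dn^jh+\sum_{0<i<j}c_{ij}(\dn^{j-i}u)\,\dn^ih.
\end{equation}
We have $\nabla_{\dn}\dn=-u\partial_r$ and $\nabla_{\dn}\partial_r=u\dn$. So for a lifted function $h$, the derivative $\dn^jh$ is a polynomial in the covariant derivatives of $h$ and the functions $\dn^iu$, $i\le j-2$.

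Apply $\dn^j$ to the Riccati equation in \eqref{polar}. By induction on $j$, the function $(\partial_r+(j+2)u)\dn^ju$ is bounded. Since $u\ge K_2$, so is $\dn^ju$. In the same way, integrating \eqref{comm} bounds $\dn^j\ln J$, and bounds $\dn^jh$ in (ii). Derivatives containing $\partial_r$ reduce to these by \eqref{polar}.

For (iii), the Hessian of the distance in $x$ is $u\,n_x\otimes n_x$ and the mixed Hessian is $-J^{-1}n_x\otimes n_y$. Here $n_x,n_y$ are the parallel unit normals at the ends of the segment. The normal $n_y$ depends on $x$ only through $\theta$, and $|\nabla_x\theta|=1/J$. Now use (i) and the symmetry in $x,y$. \qed

\smallskip

An \emph{arc} is an oriented geodesic segment in $X$. Its \emph{type} is the element $\omega\in\Gamma$ such that the lift starting in $\cF$ ends in $\omega\cF$. Its \emph{weight} is $w=\max(1,J)^{-1/2}$, where $J$ is evaluated at the ends of a lift.

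By Lemma \ref{tame}(i), arcs of the same type have comparable weights; we denote any of them by $w(\omega)$. The difference of two solutions of the Riccati equation that are at least $K_2$ decays exponentially. Hence, if an arc is cut into $n$ pieces, then
\begin{equation}\label{mult}
w(\text{arc})\le C^n\prod w(\text{pieces}).
\end{equation}
An arc of length $\ell$ has $w^2\le Ce^{-K_2\ell}$. Since the area element is $J\,dr\,d\theta$, the types of arcs of length at most $t$, $t\ge1$, satisfy
\begin{equation}\label{vol}
\sum w(\omega)^2\le Ct.
\end{equation}

We regard a closed geodesic $\gamma$ as an arc by choosing a base point on it. Let $\ell_\gamma$ be its length, $\ell_\gamma^\sharp$ its primitive length, and $P_\gamma$ its linearized Poincar\'e map. Let $\omega$ be the corresponding translation of $M$. Let $\cD(y)$ be the distance from $x$ to $\omega x$, where $x$ moves along a geodesic orthogonal to the axis of $\omega$ and $y$ is its signed distance to the axis. We claim that
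\begin{equation}\label{hess}
|\det(I-P_\gamma)|=J\,\cD''(0),\qquad c\le\cD''(0)\le C.
\end{equation}
Indeed, let $Y$ solve the Jacobi equation with $Y(0)=Y(\ell_\gamma)=1$. Then
$$
\cD''(0)=\int_0^{\ell_\gamma}(Y'^2-KY^2)\,ds=Y'(\ell_\gamma)-Y'(0).
$$
The integral is at least $c$, and the upper bound is Lemma \ref{tame}(iii). The last expression equals $(\operatorname{tr}P_\gamma-2)/J$, because $P_\gamma$ has determinant $1$ and upper right entry $J$. In particular $|\det(I-P_\gamma)|^{-1/2}$ is comparable to $w(\gamma)$.

\subsection{Arcs that shadow each other}
A \emph{system} is a finite ordered list of arcs. Its weight $w$ is the product of their weights. A measure on systems of $q$ arcs is \emph{admissible} if the systems with any given list of types have measure at most $1$. The counting measure on closed geodesics is admissible, and so is a product of admissible measures. Systems of $q$ arcs of total length at most $t$ have at most $C^qe^{Ct}$ lists of types.

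A \emph{point} of a system is an arc together with a value $s$ of its arclength parameter. We allow prolongations of the arcs when this is stated. Two points are \emph{$\epsilon$-close} if their unit tangent vectors are at distance at most $\epsilon$, up to sign. Two systems are \emph{$\epsilon$-matched} if every point of an arc of length at least $1$ in either system is $\epsilon$-close to a point of the other system, whose arcs are prolonged by $1$ at both ends.

\begin{prop}\label{count}
There are $B_1,t_0,C,c>0$ with the following property. Let $t\ge t_0$ and $\epsilon\le t^{-B_1}$. Let $\nu,\nu'$ be admissible measures on systems of $q$ and $q'$ arcs of total length at most $t$, where $1\le q+q'\le t$. Then
\begin{equation}\label{counta}
\iint_{\cA,\cB\ \epsilon\text{\rm-matched}}w(\cA)w(\cB)\,d\nu(\cA)\,d\nu'(\cB)\le t^{C(q+q')}.
\end{equation}
Suppose in addition that all arcs are primitive closed geodesics of length at least $\ln(1/\epsilon)$. Restrict the integral to pairs $\cA,\cB$ that have no geodesic in common, even up to orientation. Then it is at most $(t^C\epsilon^c)^{q+q'}$.
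\end{prop}

\noindent{\bf Proof.} Put $\ell_0=B_0\ln t$, where $B_0$ is chosen in Step 3. Below, $C_0$ denotes constants independent of $B_0$. Moving two close points for a time $O(\ell_0)$ increases their distance by a factor at most $Ce^{C\ell_0}$. We take $B_1$ so large that all such factors, even multiplied by $\ell_0$, are less than $\epsilon^{-1/8}$.

Two points lie on the same \emph{strand} if they belong to the same arc and their parameters differ by at most $r_0$. If two such points are $\epsilon'$-close, with $\epsilon'$ small, then they have the same orientation and their parameters differ by $O(\epsilon')$.

Cut every arc into consecutive \emph{blocks} of length $\ell_0$, the last one possibly shorter. The first and last blocks of each arc are called \emph{old}. Any other block is old if it contains a point $s$ that is $\epsilon^{1/4}$-close to a point $s'$ on a different strand, where
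\begin{itemize}
\item either $s'$ lies on an earlier arc, prolonged by $2\ell_0$ at both ends,
\item or $s'$ lies on the same arc and $-2\ell_0\le s'<s$.
\end{itemize}
The remaining blocks are \emph{new}. Let $e(\cA)\ge q$ be the number of old blocks of $\cA$.

We shall use two elementary facts. The type of an arc is the product of the types of its pieces. Next, suppose that the types of the pieces of an arc are known, and that the ends of a subarc are specified up to bounded errors. By convexity of the distance in $M$, this leaves at most $C_0$ possibilities for the type of any arc that \emph{follows} the subarc. Here ``follows'' means that suitable lifts have their ends within distance $1$ of each other.

\smallskip\noindent\emph{Step 1: old blocks are rare.} We claim that
\begin{equation}\label{rare}
\int_{e(\cA)=e}w(\cA)^2d\nu\le t^{Cq}\,t^{C_0e}\,e^{-K_2\ell_0e}.
\end{equation}
Specify the number of blocks in each arc and the positions of the old blocks. There are at most $t^{C_0e}$ choices. Cut each arc into its old blocks and its maximal runs of new blocks. Add two more pieces, namely its prolongations by $3\ell_0$ at both ends. We sum over the types of all these pieces in order, using \eqref{mult} and admissibility.

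The prolongations and the first and last blocks contribute at most $e^{C\ell_0q}=t^{Cq}$. Each run of new blocks contributes at most $C_0t$, by \eqref{vol}. There remain at least $e-2q$ old blocks, each with $w^2\le C_0e^{-K_2\ell_0}$. It suffices to show that each of them follows a subarc of the part already described, since its type then has at most $t^{C_0}$ possible values.

This is clear if $s'$ lies on an earlier arc. Let $s'$ lie on the same arc, and put $\tau=s-s'>r_0$.

If the orientations at $s$ and $s'$ are opposite, then $\tau>4\ell_0$. Otherwise, moving both points to their midpoint, we would find a unit vector close to its negative. So the block follows a subarc within $\ell_0$ of $s'$, which precedes the block.

If the orientations agree and $\tau\ge\ell_0$, the block follows its own translate by $-\tau$, which precedes it. If they agree and $\tau<\ell_0$, let $k\tau$ be the least multiple of $\tau$ that is at least $\ell_0$. Comparing the points $s-j\tau$ and $s-(j+1)\tau$ for $0\le j<k$, we see that the block follows its translate by $-k\tau$. This proves \eqref{rare}.

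\smallskip\noindent\emph{Step 2: a system has few partners.} Fix $\cA$ with $e(\cA)=e$, and let $\cB$ be $\epsilon$-matched with it, with $e(\cB)=e'$. Prolong the arcs of $\cA$ by $2$, and attach the prolongations to the first and last blocks. Call a block of $\cB$ \emph{forked} if it contains a point that is $\epsilon^{1/2}$-close to two points of $\cA$ on different strands. We claim that
\begin{equation}\label{fork}
\#\{\text{forked blocks of }\cB\}\le e'+3e.
\end{equation}
The later of the two points of $\cA$ lies in an old block $Q$. Suppose that two blocks $Q_1,Q_2$ of $\cB$, with $Q_1$ earlier, contain points $s_1,s_2$ that are $\epsilon^{1/2}$-close to points of the same $Q$. Moving $s_1$ by at most $\ell_0+4$ gives a point that is $\epsilon^{1/4}$-close to $s_2$. So $Q_2$ is old, unless $Q_1$ is one of the two blocks just before it on the same arc. Hence at most three new blocks of $\cB$ are associated with each $Q$, and \eqref{fork} follows.

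Cut each arc of $\cB$ of length at least $1$ into forked blocks and maximal runs of unforked blocks. A forked block follows a segment of the complete geodesic containing an arc of $\cA$. The same is true of a run. Indeed, every point $s$ of the run is $\epsilon$-close to some point $p(s)$ of $\cA$. If $|\tilde s-s|\le r_0$, then both $p(\tilde s)$ and a translate $p(s)\pm(\tilde s-s)$ are $C\epsilon$-close to $\tilde s$. They must therefore lie on the same strand. So a lift of the run stays close to a single lifted arc of $\cA$.

Thus the type of each piece has at most $t^{C_0}$ possible values. An arc shorter than $1$ has at most $C_0$ possible types. By \eqref{fork} there are at most $C_0(e+e')$ pieces. Consequently
\begin{equation}\label{degree}
\nu'\{\cB:\ \cB\text{ is $\epsilon$-matched with }\cA,\ e(\cB)=e'\}\le t^{C_0(e+e')}.
\end{equation}

\smallskip\noindent\emph{Step 3: summation.} The bound \eqref{degree} also holds with the two systems interchanged. Apply the Cauchy--Schwarz inequality and \eqref{rare}. If $B_0$ is large enough, the pairs with given $e,e'$ contribute at most
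\begin{equation}\label{schur}
t^{C_0(e+e')}\Bigl(\int_{e(\cA)=e}w^2d\nu\Bigr)^{1/2}\Bigl(\int_{e(\cB)=e'}w^2d\nu'\Bigr)^{1/2}\le t^{C(q+q')}\,t^{-(e+e')}.
\end{equation}
Summing over $e,e'$ gives \eqref{counta}.

For the last assertion, define strands on a closed geodesic by the cyclic distance. Let $\gamma$ belong to $\cB$. Some point of $\gamma$ is $C\epsilon$-close to two points of $\cA$ on different strands. Otherwise, as in Step 2, a complete lift of $\gamma$ would stay close to a lift of a geodesic of $\cA$. The two lifts would then coincide, which is excluded.

Move these three points for times up to $\ell_1=c\ln(1/\epsilon)$. They remain $\epsilon^{1/2}$-close, and the two points of $\cA$ remain on different strands. So $\gamma$ contains at least $\ell_1/\ell_0$ forked blocks. By \eqref{fork} and symmetry,
$$
4(e+e')\ge(q+q')\,\ell_1/\ell_0.
$$
Hence the last factor in \eqref{schur} is at most $\epsilon^{c(q+q')}$. \qed

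\subsection{Averaging over the metric}\label{sec:split}
Let $\lambda$ be large, and let $T$ satisfy
$$
(\ln\lambda)^2\le T\le\Lambda(\lambda)^\delta.
$$
Put $\epsilon=T^{-B_2}$. The constant $B_2\ge4B_1$ is fixed in Lemma \ref{moments}. Next we choose $B_3$ large in terms of $B_2$. Finally we choose $\delta$ so small that each fixed power of $T$ occurring below is less than $\lambda^{1/100}$, and that $\sigma_j\ge\lambda^{-1/2}$ whenever $\mu_j\le T^{B_3}$. The last requirement can be met by \eqref{model} and the definition of $\Lambda$.

Put $\sigma=T^{B_3}/\lambda$. For $\mu_j\le T^{B_3}$ we have $\sigma\le\sigma_j$. So $\sigma_j\zeta_j$ is the sum of $\sigma\xi_j$, with $\xi_j$ standard Gaussian, and of an independent Gaussian variable. This gives a splitting
\begin{equation}\label{split}
g=g_*+Vg_0=(1+W)g_*,\qquad V=\sigma\sum_{\mu_j\le T^{B_3}}\xi_je_j,
\end{equation}
where $g_*$ is independent of the vector $\xi\in\reals^D$, and $D\le CT^{2B_3}$.

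Put $\Xi=T^{3B_3}$. The probability that $|\xi|>\Xi/2$ is at most $e^{-c\Xi^2}$. If $g\in\cG_\kappa$ and $|\xi|\le\Xi$, then $g_*\in\cG_{2\kappa}$. \emph{We condition on $g_*\in\cG_{2\kappa}$}, write $\EE$ for the expectation in $\xi$, and set
$$
\|F\|_p=\bigl(\EE\,{\bf1}_{|\xi|\le\Xi}|F|^p\bigr)^{1/p}.
$$
The function $W$ is linear in $\xi$. On the complex ball $|\xi|\le2\Xi$ it satisfies
\begin{equation}\label{Wsmall}
\|W\|_{C^{50}}\le T^{60B_3}/\lambda.
\end{equation}
An \emph{amplitude} is a holomorphic function of $\xi$ on this ball. Bounds on amplitudes refer to the whole ball.

For an arc $\gamma$ put
$$
\psi(\gamma)=\frac12\int_\gamma W\,ds.
$$
This is the first variation of its length. It is linear in $\xi$ and does not depend on the orientation. For a system $\cA$, let $\psi(\cA)$ be the sum over its arcs.

\begin{lemma}\label{nonstat}
Let $\cA,\cB$ be systems of at most $T^4$ arcs, of total length at most $T^4$, that are not $\epsilon$-matched. Attach to each arc a number $z_\gamma\in[\lambda T^{-4},\lambda T^4]$, and put
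$$
\Phi=\sum_{\gamma\in\cA}z_\gamma\psi(\gamma)-\sum_{\gamma\in\cB}z_\gamma\psi(\gamma).
$$
Then $|\EE\,e^{i\Phi}|\le e^{-T^9}$. Also $|\EE\,{\bf1}_{|\xi|\le\Xi}Pe^{i\Phi}|\le e^{-T^9}$ for every amplitude $P$ with $|P|\le1$.
\end{lemma}

\noindent{\bf Proof.} By symmetry, we may assume that an arc of $\cA$ of length at least $1$ has a point that is not $\epsilon$-close to the prolonged system $\cB$. Take a subarc $I$ of length $r_0$ containing this point. Cut $\cB$ into at most $CT^4$ segments of length at most $r_0$, and put $d=\epsilon T^{-5}$.

Suppose that two points of $I$ at distance $l$ from each other both lie within distance $d$ of the same segment. Then all points of $I$ are $Cd/l$-close to the prolongation of that segment, so $l\le Cd/\epsilon$. Hence the points of $I$ within distance $d$ of $\cB$ have total length at most $C/T$. It follows that some ball of radius $d$ centered on $I$ misses $\cB$.

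Let $0\le\chi\le1$ be supported in this ball and equal to $1$ on the ball of half the radius, with $\|\chi\|_{L^2}\le1$ and $\|\chi\|_{H^3}\le Cd^{-2}$. We have $\Phi=m(V)$, where $m$ is a signed measure that is positive along $\cA$ and negative along $\cB$. Its total variation is at most $C\lambda T^8$, and $m(\chi)\ge c\lambda T^{-4}d$.

Let $\Pi$ be the orthogonal projection onto the span of the $e_j$ with $\mu_j\le T^{B_3}$. Sobolev's inequality gives $\|\chi-\Pi\chi\|_\infty\le CT^{-B_3}d^{-2}$. So $m(\Pi\chi)\ge c\lambda T^{-4}d$ if $B_3$ is large. Now $\Phi={\bf k}\cdot\xi$ with ${\bf k}_j=\sigma m(e_j)$, and
$$
|{\bf k}|\ge\sigma\,m(\Pi\chi)\ge T^{10}
$$
for large $B_3$. This gives the first bound.

For the second, rotate the coordinates so that ${\bf k}$ points along the positive first axis, and write $\xi=(\xi_1,\xi')$. Up to an error $2e^{-c\Xi^2}$ we may integrate over $|\xi_1|,|\xi'|\le\Xi/2$. Moving the contour in $\xi_1$ to $\im\xi_1=1$ gives the bound $C(e^{-|{\bf k}|}+e^{-c\Xi^2})$. \qed

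\begin{lemma}\label{Lp}
Let $\nu$ be an admissible measure on systems of $q\le T$ arcs of total length at most $l$, where $2\le l\le9T$. Let $P(\cA,\xi)$ be amplitudes with $|P(\cA,\xi)|\le w(\cA)$, and let $z\in[\lambda/2,\lambda T^2]$. Then for integers $1\le p\le T$,
$$
\Bigl\|\int P(\cA,\xi)\,e^{iz\psi(\cA)}\,d\nu(\cA)\Bigr\|_p\le(pql)^{Cq},
$$
where $C$ does not depend on $B_2,B_3$.
\end{lemma}

\noindent{\bf Proof.} Expand the moment of order $2p$ as an integral over pairs of systems of $pq$ arcs each. The conjugate factors are the amplitudes $\overline{P(\cA,\bar\xi)}$. The matched pairs are estimated by \eqref{counta} with $t=\max(t_0,2pql)\le T^4$. By Lemma \ref{nonstat}, the other pairs contribute at most $e^{CT^4-T^9}$. \qed

\section{Trace asymptotics for polynomially long times}
\subsection{The trace formula}
We keep the setting of section \ref{sec:split}. Call a real function $f$ a \emph{test function} if $\supp\hat f\subset[-T,T]$ and $\|\hat f\|_{C^{10}}\le T$. Put
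$$
S_f(E)=\int f(x-E)\,dR(x),
$$
where $R$ is the remainder for the metric $g=(1+W)g_*$.

\begin{theorem}\label{trace}
For every test function $f$, every $E\in[\lambda,2\lambda]$ and every integer $1\le p\le T$,
$$
\Bigl\|S_f(E)-2\re\sum_\gamma\frac{\ell_\gamma^\sharp\,\overline{\hat f(\ell_\gamma)}}{\sqrt{|\det(I-P_\gamma)|}}\,e^{iE(\ell_\gamma+\psi(\gamma))}\Bigr\|_p\le\lambda^{-1/20}.
$$
The sum runs over the oriented closed geodesics of $g_*$.
\end{theorem}

The proof occupies the rest of this section, in which $C$ may depend on $B_3$. We express $S_f$ through the resolvent, expand the resolvent in broken geodesics, and estimate all the errors by Lemma \ref{Lp}.

\subsection{Reduction to the resolvent}
Let $\eta$ be a large constant, chosen in section \ref{sec:broken}. For $|\im z|\le\eta$ we have $|f(z)|\le CT^2e^{T|\im z|}(1+|z|)^{-10}$. Put
$$
F(z)=f(z-E)\exp\bigl(-(z-E)^4/\lambda^3\bigr).
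$$
On the real axis, $|F(x)-f(x-E)|\le CT^2\lambda^{-3}(1+|x-E|)^{-6}$. Since $N(x)\le C(1+x)^2$, replacing $f(x-E)$ by $F(x)$ changes $S_f(E)$ by $O(T^2/\lambda)$.

Let $G_z(x,y)$ be the kernel of $(\Delta_*-z^2(1+W))^{-1}$ with respect to the area of $g_*$. It is also the kernel of $(\Delta_g-z^2)^{-1}$ with respect to the area $dA_g$ of $g$. Define
$$
\tau(z)=\int_X\Bigl[G_z(x,y)+\frac1{2\pi}\ln\operatorname{dist}(x,y)\Bigr]_{y=x}dA_g(x).
$$
Then $\tau(i)$ is real, and $\tau(z)-\tau(i)=\sum_j\bigl((\lambda_j^2-z^2)^{-1}-(\lambda_j^2+1)^{-1}\bigr)$. Cauchy's formula gives
\begin{equation}\label{cauchy}
\sum_j\bigl(F(\lambda_j)+F(-\lambda_j)\bigr)=\frac2\pi\im\int_{\im z=\eta}F(z)\,z\,\tau(z)\,dz.
\end{equation}
On this line $\tau$ grows at most polynomially. So the terms $F(-\lambda_j)$, and the part of the integral with $\re z\notin[\lambda/2,3\lambda]$, are $O(e^{-c\lambda})$. From now on $z$ lies in the rectangle
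\begin{equation}\label{rect}
\lambda/2\le\re z\le3\lambda,\qquad0\le\im z\le\eta.
\end{equation}

\subsection{Hadamard parametrix}
Let $H=\frac i4H_0^{(1)}$, where $H_0^{(1)}$ is the Hankel function. Then $H''+H'/\zeta+H=0$. In the sector $|\arg\zeta|\le\pi/4$ we have, with a real constant $c_0$,
\begin{gather*}
H=-\frac{\ln\zeta}{2\pi}+\frac i4+c_0+o(1),\qquad H'=O(|\zeta|^{-1})\qquad(\zeta\to0),\\
H=\frac{e^{i\zeta+i\pi/4}}{\sqrt{8\pi\zeta}}\bigl(1+O(|\zeta|^{-1})\bigr),\qquad H'-iH=e^{i\zeta}O(|\zeta|^{-3/2})\qquad(\zeta\to\infty).
\end{gather*}

Fix $y\in M$ and use polar coordinates centered at $y$. Put
$$
\psi=\frac12\int_0^rW\,dr,\qquad\tilde r=r+\psi,\qquad a=(r/J)^{1/2}.
$$
Below, $H$ and $H'$ are evaluated at $z\tilde r$. Using \eqref{polar} and $2\partial_r\ln a=1/r-u$, we find for any function $h$ that
$$
\bigl(z^2(1+W)-\Delta_*\bigr)(Hah)=a\bigl(H\,\cP h+zH'\,(2\partial_rh+\cQ h)\bigr),
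$$
where
\begin{align*}
\cP h&=-z^2\bigl(W^2/4+(\dn\psi)^2\bigr)h-a^{-1}\Delta_*(ah),\\
\cQ h&=W\partial_rh+2\,\dn\psi\,\dn h+(\cQ1)h,\\
\cQ1&=\frac{\partial_rW}2+\dn^2\psi+2\,\dn\psi\,\dn\ln a-\frac{(\dn\psi)^2}{\tilde r}+\Bigl(1+\frac W2\Bigr)\frac{\psi-rW/2}{r\tilde r}.
\end{align*}
Set
$$
b=\frac i{2z}\int_0^r(\cP1+iz\cQ1)\,dr,\qquad U=Ha(1+b).
$$
Then $z(2\partial_rb+\cQ1)=i\cP1$. In the sense of distributions we obtain
$$
\bigl(\Delta_*-z^2(1+W)\bigr)U=\delta_y-\cE,\qquad
\cE=a\bigl(H\,\cP b+zH'\,\cQ b+i(H'-iH)\,\cP1\bigr).
$$

We claim that $\cP1$, the coefficients of $z\cQ$, and the functions $zb$, $z\nabla b$, $zr\cP b$ are all $O(T^C(1+r)^C)$. For $r\ge r_0$ this follows from \eqref{Wsmall} and Lemma \ref{tame}. For $r\le r_0$, the functions $a$ and $\psi/r$ are smooth in normal coordinates, and $\psi/r=W/2$ at the origin. Hence $\cP1$, the coefficients of $\cQ$, and $b/r$ are smooth functions of $(r,\theta)$ up to $r=0$, and the claim follows from \eqref{Wsmall}. Here ``smooth'' refers to the few derivatives that we use.

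Consequently
\begin{equation}\label{UE}
\begin{aligned}
|e^{-iz\tilde r}U|&\le T^C(1+r)^C\,w\,(\lambda r)^{-1/2},\\
|e^{-iz\tilde r}\cE|&\le T^C(1+r)^C\,w\,(\lambda r)^{-5/4},
\end{aligned}
\end{equation}
where $w$ is the weight of the segment from $y$ to $x$. The functions inside the absolute values are holomorphic in $z$ and $\xi$. The bounds hold on the rectangle \eqref{rect} and on the complex ball $|\xi|\le2\Xi$.

\subsection{Expansion in broken geodesics}\label{sec:broken}
Let $\xi$ be real and $\im z=\eta$, so that $|e^{iz\tilde r}|\le e^{-\eta r/2}$. Choose $\eta\ge1$ so large that $\sum_\Gamma(1+r)^Ce^{-\eta r/4}$ is uniformly bounded. Summing $U$ and $\cE$ over $\Gamma$, we get operators ${\bf U}$ and ${\bf E}$ on $C(X)$, with $\|{\bf E}\|\le1/\lambda$. Hence $G_z=\sum_{k\ge0}{\bf U}{\bf E}^k$, and
$$
\tau=\tau_{\rm id}+\sum_{k\ge0}\tau_k.
$$
The term $\tau_{\rm id}$ comes from the identity element of $\Gamma$ in ${\bf U}$. It equals
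\begin{equation}\label{id}
\tau_{\rm id}(z)=A\Bigl(\frac i4-\frac{\ln z}{2\pi}\Bigr)+\text{a bounded real constant}.
\end{equation}
The term $\tau_k$ is an integral over closed chains of $k+1$ arcs, taken with respect to the area measure on the vertices. For $k=0$ the chains are the non-contractible geodesic loops. The integrand is the product of one factor $U$, of $k$ factors $\cE$, and of $1+W$ at one vertex.

Let $r_1,\dots,r_{k+1}$ be the lengths of the arcs. Multiply the measure on chains by
$$
C^{-k-1}\max(1,r_1^{-1/2})\prod_{j>1}\max(1,r_j^{-5/4}).
$$
The result is admissible. Indeed, for $k\ge1$ first integrate over the vertex between the first two arcs. This gives a bounded quantity by H\"older's inequality, since $\frac12+\frac54<2$. Then integrate over the other vertices one at a time.

By \eqref{UE}, the chains with $k\ge T$ or with total length at least $8T$ contribute at most $\lambda^Ce^{-2\eta T}$ to $\tau$. Since $|F|\le CT^2e^{\eta T}$, their contribution to \eqref{cauchy} is at most $\lambda^Ce^{-T}$, which is negligible. We may therefore assume that $k<T$. We may also insert a smooth cutoff $\vartheta$ of the total length, with bounded derivative, equal to $1$ up to $8T$ and to $0$ beyond $9T$.

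The truncated terms are holomorphic and $O(e^{CT})$ on the rectangle \eqref{rect}. So we can move the contour in \eqref{cauchy} to the real segment $[\lambda/2,3\lambda]$, with an error $O(e^{-c\lambda})$. From now on $z$ is real and $\tau_k$ denotes the truncated term. By \eqref{UE} and Lemma \ref{Lp},
\begin{equation}\label{broken}
\sum_{1\le k<T}\|z\tau_k(z)\|_p\le\sum_{k\ge1}T^C\lambda^{1/2}\bigl(T^C\lambda^{-5/4}\bigr)^k\le\lambda^{-1/2}.
\end{equation}

\subsection{Stationary phase near closed geodesics}
On a geodesic loop of length at most $9T$,
$$
(1+W)U=\frac{e^{i\pi/4}}{\sqrt{8\pi zJ}}\,e^{iz(r+\psi)}\bigl(1+O(T^C/\lambda)\bigr).
$$
The $O$-term is an amplitude. By Lemma \ref{Lp} it contributes $O(T^C\lambda^{-1/2})$ to $\|z\tau_0\|_p$.

Unfold the main term over the conjugacy classes of $\Gamma$, that is, over the oriented closed geodesics $\gamma$. Let $(s,y)$ be Fermi coordinates along the axis of $\gamma$. The area element is $j\,ds\,dy$, where $j(s,0)=1$ and $|\partial_y\ln j|\le K_1$. The contribution of $\gamma$ to $\tau_0$ is
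\begin{equation}\label{cyl}
\frac{e^{i\pi/4}}{\sqrt{8\pi z}}\int_0^{\ell_\gamma^\sharp}\!\int_\reals J^{-1/2}\,\vartheta(\cD)\,e^{iz\psi}\,e^{iz\cD}\,j\,dy\,ds.
\end{equation}
For fixed $s$ the function $\cD(y)$ is convex, with $\cD(0)=\ell_\gamma$ and $\cD'(0)=0$. By Lemma \ref{tame}(iii), $\cD''$ and $\cD'''$ are bounded. So \eqref{hess} gives $|\cD'(y)|\ge c\min(1,|y|)$. The functions $J$ and $\psi$ are symmetric in the two ends of the arc. Hence Lemma \ref{tame} also gives $|\partial_y\ln J|\le C$ and $|z\,\partial_y\psi|\le T^C$.

Put $y_0=\lambda^{-2/5}$. Split \eqref{cyl} by a smooth cutoff that equals $1$ for $|y|\le y_0$ and $0$ for $|y|\ge2y_0$.

In the outer part, integrate by parts once using $e^{iz\cD}=(iz\cD')^{-1}\partial_ye^{iz\cD}$. With respect to the area measure, the new integrand is $e^{iz\psi}$ times an amplitude bounded by
$$
T^C\lambda^{-1}\,w\,\max(1,y^{-2})\,{\bf1}_{|y|\ge y_0}.
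$$
The area measure on geodesic loops, multiplied by $c\,y_0\max(1,y^{-2}){\bf1}_{|y|\ge y_0}$, is admissible. By Lemma \ref{Lp}, the outer parts of all the classes together contribute at most $T^C\lambda^{-1/2}y_0^{-1}=T^C\lambda^{-1/10}$ to $\|z\tau_0\|_p$.

In the inner part, factor out $e^{iz(\ell_\gamma+\psi(\gamma))}$. Freeze the remaining amplitude at $y=0$, replace $\cD-\ell_\gamma$ by $\cD''(0)y^2/2$, and complete the Fresnel integral. Up to a factor $T^Cw(\gamma)$, the three errors are $y_0^2$, $\lambda y_0^4$ and $(\lambda y_0)^{-1}$. By \eqref{hess}, the inner part of the double integral is therefore
$$
e^{iz(\ell_\gamma+\psi(\gamma))}\Bigl(\ell_\gamma^\sharp\,\vartheta(\ell_\gamma)\,e^{i\pi/4}\sqrt{\frac{2\pi}{z|\det(I-P_\gamma)|}}+O\bigl(T^C\lambda^{-3/5}w(\gamma)\bigr)\Bigr).
$$
The $O$-term is again an amplitude, and it vanishes for $\ell_\gamma>9T$. Applying Lemma \ref{Lp} to the counting measure and using \eqref{broken}, we obtain
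\begin{equation}\label{density}
\Bigl\|\sum_{0\le k<T}z\tau_k(z)-\frac i2\sum_\gamma\frac{\ell_\gamma^\sharp\,\vartheta(\ell_\gamma)\,e^{iz(\ell_\gamma+\psi(\gamma))}}{\sqrt{|\det(I-P_\gamma)|}}\Bigr\|_p\le T^C\lambda^{-1/10}.
\end{equation}

\subsection{End of the proof of Theorem \ref{trace}}
Insert \eqref{id} and \eqref{density} into \eqref{cauchy}. The term $\tau_{\rm id}$ gives $\frac A{2\pi}\int F(x)\,x\,dx$, which is the Weyl term. By Minkowski's inequality, the error in \eqref{density} contributes at most $T^C\lambda^{-1/10}$.

Finally, $|\psi(\gamma)|\le T^C/\lambda$ on the complex ball. Hence
$$
\int_{\lambda/2}^{3\lambda}F(z)\,e^{iz(\ell_\gamma+\psi(\gamma))}dz=e^{iE(\ell_\gamma+\psi(\gamma))}\Bigl(2\pi\overline{\hat f(\ell_\gamma)}+O(T^C/\lambda)\Bigr).
$$
The $O$-term is an amplitude, so Lemma \ref{Lp} applies to it as well. Since $\vartheta=1$ on the support of $\hat f$, the theorem follows. \qed

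\section{Proofs of the main theorems}
\subsection{Short and imprimitive geodesics}
Put $\ell_*=B_4\ln T$, with a large constant $B_4\ge B_2$. Let $\sum'$ denote summation over the \emph{unoriented} primitive closed geodesics with $\ell_*\le\ell_\gamma\le T$. For a test function $f$ put
$$
Y_f(E)=\re{\sum}'c_\gamma e^{iE\psi(\gamma)},\qquad
c_\gamma=\frac{4\ell_\gamma\,\overline{\hat f(\ell_\gamma)}\,e^{iE\ell_\gamma}}{\sqrt{|\det(I-P_\gamma)|}},\qquad
v_f=\frac12{\sum}'|c_\gamma|^2.
$$
The two orientations of a geodesic have been combined into one term. This is the source of the factor $2$ in $\Sigma^2_{\rm GOE}$. We have $|c_\gamma|\le CT^2w(\gamma)$, and $|c_\gamma|\le T^{-10}$ if $B_4$ is large.

\begin{lemma}\label{reduce}
Under the assumptions of Theorem \ref{trace},
$$
\|S_f(E)-Y_f(E)\|_p\le\frac2T+(p\ln T)^C\max_{|t|\le\ell_*}|\hat f(t)|.
$$
\end{lemma}

\noindent{\bf Proof.} Apply Theorem \ref{trace}. The geodesics shorter than $\ell_*$ are estimated by Lemma \ref{Lp} with $l=\ell_*$.

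It remains to treat the iterates $\gamma^m$, with $\gamma$ primitive, $2\le m\le CT$ and $m\ell_\gamma\ge\ell_*$. The expanding eigenvalue of $P_\gamma$ is at least $e^{K_2\ell_\gamma}$. So
$$
|\det(I-P_\gamma^m)|^{-1/2}\le Cw(\gamma)\,e^{-K_2\ell_*/4}.
$$
For each $m$, apply Lemma \ref{Lp} to the sum over $\gamma$, with $z=mE$. The total is at most $T^Ce^{-K_2\ell_*/4}$, which is less than $1/T$ for large $B_4$. \qed

\subsection{The diagonal approximation}
Let $m_p(f)$ be the $p$-th moment of $\sum'|c_\gamma|\cos\theta_\gamma$, where the angles $\theta_\gamma$ are independent and uniform. It vanishes for odd $p$. For even $p$,
\begin{equation}\label{gauss}
(p-1)!!\,v_f^{p/2}\bigl(1-p^2T^{-20}/v_f\bigr)\le m_p(f)\le(p-1)!!\,v_f^{p/2}.
\end{equation}
The upper bound holds because the even moments of $\cos\theta$ are at most those of a Gaussian variable with the same variance. The lower bound comes from the terms in which $p/2$ distinct geodesics occur twice each.

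Call a pair $E,E'\in[\lambda,2\lambda]$ \emph{resonant} if $|nE+n'E'|<\lambda T^{-4}$ for some integers $(n,n')\ne(0,0)$ with $|n|,|n'|\le T$. The resonant pairs have measure at most $C\lambda^2T^{-2}$.

\begin{lemma}\label{moments}
Let $f,f'$ be test functions, and let $\bar v\ge\max(1,v_f,v_{f'})$. Put $M_p=(p\bar v)^{p/2}$ and $M_0=1$. Let $0\le p,p'\le T$ be integers and $E,E'\in[\lambda,2\lambda]$. If the pair $E,E'$ is not resonant, or if $p'=0$, then
$$
\bigl|\EE\,Y_f(E)^pY_{f'}(E')^{p'}-m_p(f)\,m_{p'}(f')\bigr|\le M_pM_{p'}/T.
$$
\end{lemma}

\noindent{\bf Proof.} Write the real parts as half sums of conjugate terms and expand. Each term is a constant multiple of $e^{i\Phi}$, where
$$
\Phi={\sum}'(n_\gamma E+n'_\gamma E')\,\psi(\gamma).
$$
Here the integers $n_\gamma$ and $n'_\gamma$ are the net exponents coming from the first and the second power. The terms in which all these exponents vanish add up to $m_p(f)m_{p'}(f')$.

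Fix exponents $(n_\gamma)$, and put $|n|=\sum|n_\gamma|$. A term of the first power with these exponents consists of $|n|$ prescribed factors, placed in at most $p^{|n|}$ ways, and of $p-|n|$ factors with zero net exponents. By \eqref{gauss}, the absolute values of the coefficients of these terms add up to at most
$$
m_{p-|n|}(f)\prod_\gamma(p|c_\gamma|)^{|n_\gamma|}\le M_p\prod_\gamma(p|c_\gamma|)^{|n_\gamma|}.
$$
The same holds for the second power, whose coefficients we denote by $c'_\gamma$. For a fixed $\gamma$, the sum of $(p|c_\gamma|)^{|n_\gamma|}(p'|c'_\gamma|)^{|n'_\gamma|}$ over $(n_\gamma,n'_\gamma)\ne(0,0)$ is at most $T^4w(\gamma)$.

Divide the geodesics with $(n_\gamma,n_\gamma')\ne(0,0)$ into two systems $\cA$ and $\cB$, according to the sign of $n_\gamma E+n'_\gamma E'$. By assumption, the absolute values of these numbers lie in $[\lambda T^{-4},\lambda T^4]$. The two systems have no geodesic in common. All their geodesics are primitive and have length at least $\ln(1/\epsilon)$.

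Apply Lemma \ref{nonstat} to the unmatched pairs, and the last assertion of Proposition \ref{count}, with $t=T^4$, to the matched ones. The difference to be estimated is at most
$$
M_pM_{p'}\Bigl(e^{CT^4-T^9}+\sum_{q+q'\ge1}(T^C\epsilon^c)^{q+q'}\Bigr).
$$
Here $C$ and $c$ do not depend on $B_2$. We now fix $B_2$ so that $T^C\epsilon^c\le T^{-2}$, and the lemma follows. \qed

\smallskip

Fix $\theta\in(1,2]$, and let $\langle\cdot\rangle$ denote the average over $E\in[\lambda,\theta\lambda]$. Allow the test function $f$ to depend measurably on $E$. Suppose that $\max(1,v_f)\le\bar v$ for all $E$, and that $2p\le T$. Then
\begin{equation}\label{var}
\EE\,\bigl\langle Y_f(E)^p-m_p(f)\bigr\rangle^2\le C_\theta\,2^pM_p^2/T.
\end{equation}
To see this, write the square as an average over pairs $E,E'$. For non-resonant pairs use Lemma \ref{moments} directly. For resonant pairs use the Cauchy--Schwarz inequality and the bound $\EE\,Y_f^{2p}\le2M_{2p}=2^{p+1}M_p^2$, which follows from the case $p'=0$.

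\subsection{Application of thermodynamic formalism}
We use the following theorem of Parry \cite{Pa}, see also \cite[Chapter 7]{PP}. Let $\varphi$ be a H\"older function on the unit tangent bundle of a closed negatively curved surface, with topological pressure $\mathsf P>0$. Then
$$
\sum_{\ell_\gamma\le t}\ell_\gamma\exp\Bigl(\int_\gamma\varphi\Bigr)\sim\frac{e^{\mathsf Pt}}{\mathsf P}\qquad(t\to\infty),
$$
where the sum runs over the oriented primitive closed geodesics.

\begin{lemma}\label{sumrule}
Fix $g\in\cG_\kappa$. For each $\lambda$ let $g=(1+W)g_*$, with $W$ real and satisfying \eqref{Wsmall}. Then as $\lambda\to\infty$, uniformly for $\ell_*\le t\le T$, the oriented primitive closed geodesics of $g_*$ satisfy
$$
\sum_{\ell_\gamma\le t}\frac{\ell_\gamma}{|\det(I-P_\gamma)|}=(1+o(1))\,t.
$$
\end{lemma}

\noindent{\bf Proof.} Let $\mathcal H$ be the Sinai--Ruelle--Bowen potential of $g$. Then $\exp\int_\gamma\mathcal H$ is the expanding eigenvalue of $P_\gamma$, and $-\mathcal H$ has pressure zero. Apply Parry's theorem to $\varphi=1-\mathcal H$ and sum by parts. This gives the asymptotics for the closed geodesics of $g$.

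It remains to compare the two metrics. Put $\iota=\|W\|_{C^3}$. Lengths of homotopic closed geodesics for $g$ and $g_*$ agree up to a factor $1+O(\iota)$. A lifted closed $g$-geodesic has $g_*$-geodesic curvature $O(\iota)$. Let $y$ be its largest distance from the corresponding $g_*$-axis. At that point it touches an equidistant curve from inside, and this curve has curvature at least $K_2\tanh(K_2y)$. Hence $y=O(\iota)$.

Parametrize both geodesics by arclength along the axis. The coefficients of their Riccati equations then differ by $O(\iota)$. The difference of the positive periodic solutions satisfies a linear equation with a damping coefficient at least $c$, so it is $O(\iota)$ as well. The logarithm of the expanding eigenvalue is the integral of this solution. For lengths up to $2T$, the two logarithms therefore differ by $O(T\iota)=o(1)$. \qed

\subsection{Proof of Theorem \ref{goe}}\label{sec:goe}
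We first describe the setting shared by the three proofs. Fix $\kappa$ and work on the event $g\in\cG_\kappa$. Let $\lambda$ run through the sequence $\theta^n$, and realize all the splittings \eqref{split} on one probability space. The parameter $T$ will be comparable to a fixed positive power of $\Lambda(\lambda)$. Hence $\sum_nT^{-c}<\infty$ for every $c>0$.

By the Borel--Cantelli lemma, almost surely $|\xi|\le\Xi$ for all large $n$. So $g_*\in\cG_{2\kappa}$ and Lemma \ref{sumrule} applies. The quantities $v_f$ depend only on $g_*$. Bounds on them that hold for all large $n$ may therefore be assumed when we condition on $g_*$.

Now let $f\ne0$ and $L=\Lambda(E)^\alpha$ be as in the theorem. Put $f_L(x)=f(Lx)$ and $T=C_f\Lambda(2\lambda)^\alpha$, where $C_f$ is large. Then $f_L$ is a test function, $L$ is comparable to $T$, and $Z(E)=S_{f_L}(E)$. By Lemma \ref{sumrule} and summation by parts, uniformly in $E\in[\lambda,\theta\lambda]$,
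$$
v_{f_L}=\frac8{L^2}{\sum}'\frac{\ell_\gamma^2\,|\hat f(\ell_\gamma/L)|^2}{|\det(I-P_\gamma)|}\longrightarrow4\int_0^\infty t\,|\hat f(t)|^2dt=\Sigma^2_{\rm GOE}(f).
$$

Fix $p$. Since $|\hat f_L|\le C/T$, Lemma \ref{reduce} gives $\|Z-Y_{f_L}\|_p\le T^{-1/2}$. Combine this with \eqref{var} and Markov's inequality. Outside an event of probability $O(T^{-1/4})$ we have
$$
\langle|Z-Y_{f_L}|^p\rangle\le T^{-1/4},\qquad|\langle Y_{f_L}^p-m_p(f_L)\rangle|\le T^{-1/4}.
$$
Almost surely these inequalities hold for every $p$ and all $n\ge n_0(p)$. By \eqref{gauss}, the moments $\langle Z^p\rangle$ then converge to those of the required Gaussian law.

This holds simultaneously for all rational $\theta\in(1,2]$. An arbitrary interval $[\lambda,2\lambda]$ is a union of intervals $[\theta^n,\theta^{n+1}]$ and of two end pieces of relative length $O(\theta-1)$. By the Cauchy--Schwarz inequality, the end pieces contribute $O_p(\theta-1)$ to the $p$-th moment. Letting $\theta\to1$ gives convergence of all moments, and hence convergence in distribution. \qed

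\subsection{Proof of Theorem \ref{lower}}
For $r_0\le L'\le L\le T$, let $f=f_{L,L'}$ be the Schwartz function with derivative $\rho_{L'}-\rho_L$. It is a test function, and
\begin{equation}\label{band}
S_f=\rho_L*R-\rho_{L'}*R,\qquad|\hat f(t)|=\frac{|\hat\rho(t/L)-\hat\rho(t/L')|}{|t|}.
\end{equation}

Use the setting of section \ref{sec:goe} with $\theta=11/10$ and $T=\Lambda(\lambda)^\delta$. Take $L=T$ and $L'=\sqrt T$. Then $\hat f$ vanishes on $[-\ell_*,\ell_*]$, and $|\hat f(t)|=1/(2\pi t)$ for $\sqrt T\le t\le T/2$. Applying Lemma \ref{sumrule} on dyadic intervals gives $c\ln T\le v_f\le C\ln T$.

Take $\bar v=v_f$, and let $p\le c_1\ln T$ be even. By \eqref{gauss}, $m_p(f)\ge c^pM_p$. By \eqref{var}, the inequality $\langle Y_f^p\rangle\ge m_p(f)/2$ fails with probability at most $C^p/T$. This is less than $T^{-1/2}$ if $c_1$ is small. By Lemma \ref{reduce}, the inequality $\langle|S_f-Y_f|^p\rangle\le1$ fails with probability at most $(2/T)^p$.

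Hence almost surely, for all large $n$ and all even $p$ with $2\le p\le c_1\ln T$,
\begin{equation}\label{Slow}
\langle|S_f|^p\rangle^{1/p}\ge c\sqrt{p\ln T}.
\end{equation}

Let $x$ be large. The interval $[x,2x]$ contains an interval $[\lambda,\theta\lambda]$, with $\lambda=\theta^n$, at distance at least $x/10$ from its ends. Use \eqref{band}, Young's inequality, the rapid decay of $\rho$, and the trivial bound $|R(E)|\le C(1+E)^2$. We get
$$
\langle|S_f|^p\rangle^{1/p}\le C\Bigl(\frac1x\int_x^{2x}|R(E)|^pdE\Bigr)^{1/p}+1.
$$
Together with \eqref{Slow}, this proves the theorem for even $p\le c_1\ln T$. Since $\ln T$ is comparable to $\ln\Lambda(x)$, the full range of $p$ follows from the monotonicity of $L^p$ means. Finally, take the union over $\kappa$. \qed

\subsection{Proof of Theorem \ref{upper}}
Use the setting of section \ref{sec:goe} with $\theta=2$ and $T=\Lambda(\lambda)^\delta$. Let $f=f_{L,r_0}$, where $1\le L\le T$. Then $|\hat f(t)|\le C\min(1,1/|t|)$. By Lemma \ref{sumrule}, $v_f\le C\ln T$ uniformly in $L$.

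Take $p=2\lceil\ln\lambda\rceil$. Lemma \ref{reduce}, and Lemma \ref{moments} with $p'=0$, give $\|S_f(E)\|_p\le(\ln\lambda)^C$. By Markov's inequality,
$$
|S_f(E)|\le e^{20}(\ln\lambda)^C
$$
outside an event of probability $\lambda^{-40}$. Apply this at the points of a grid of mesh $\lambda^{-10}$ in the rectangle $E\in[\lambda,2\lambda]$, $L\in[1,T]$. By \eqref{band}, $S_f(E)$ is Lipschitz in $(E,L)$ with constant $O(\lambda^4)$. So almost surely, for all large $n$, the bound holds on the whole rectangle with a larger $C$.

It remains to estimate $\rho_{r_0}*R$. The Fourier transform of $\rho_{r_0}$ is supported within the injectivity radius. The short-time expansion of the wave trace \cite[Proposition 2.1]{DG}, whose second coefficient vanishes for the Laplacian, gives $(\rho_{r_0}*dR)(E)=O(1/E)$. This estimate follows from finitely many terms of the Hadamard parametrix, so it holds for $C^{50}$ metrics. Integrating, we get $(\rho_{r_0}*R)(E)=O(\ln E)$. The theorem now follows from \eqref{band}, after decreasing $\delta$ and taking the union over $\kappa$. \qed

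\end{document}
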